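\documentclass[12pt]{amsart}
\usepackage{amssymb}

\subjclass[2020]{53D37, 53D40, 35A27}
\keywords{Fukaya category, microlocal sheaf, Lagrangian submanifold, stationary phase}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\RG}{{\mathrm R}\Gamma}
\newcommand{\sHom}{{\mathcal H}om}
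\newcommand{\muhom}{\mu hom}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Oscillatory sheaves and the Fukaya category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Following ideas of Tsygan, Tamarkin and Guillermou, we attach to two Lagrangian submanifolds of a closed monotone symplectic manifold a sheaf on the space of Hamiltonians. We prove that, with coefficients in $\Z/2$, this sheaf is determined by its microsupport and microlocal type, and that these sheaves have a unique nonzero multiplication. The resulting category is the Fukaya category with its action filtration. If the Maslov number is at least three, its construction uses no holomorphic curves.
\end{abstract}

\maketitle

\section{Introduction}

The Fukaya category is defined by counting holomorphic polygons. Bressler and Soibelman \cite{BS} proposed to look for it among modules over deformation quantization. Such modules see the intersections of Lagrangian submanifolds. They do not see the polygons, whose weights are exponentially small in $\hbar$. Tsygan \cite{Ts1} therefore introduced oscillatory modules, on which all quantized symplectomorphisms $\exp(\frac1{i\hbar}S)$ act, and he recovered from them the theta functions in the Fukaya category of the two-torus. The question behind that work is whether microlocal data determine the polygon counts on a closed symplectic manifold. We prove that they do in the monotone case, with coefficients in $\F=\Z/2$.

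We keep Tsygan's principle that all Hamiltonians should act, and we apply it to matrix coefficients. Let $L_i,L_j$ be Lagrangian submanifolds and $H$ a time-dependent Hamiltonian. The stationary phase expansion of the matrix coefficient of the quantized flow of $H$ between $L_i$ and $L_j$ has one term for each trajectory $\gamma$ from $L_i$ to $L_j$. The phase of this term is given by the action $\cA_H(\gamma)$ and the Maslov index. In Tamarkin's dictionary \cite{Ta1}, an exponential with phase $S$ becomes the constant sheaf on $\{a<S\}$, where $a$ is an additional real variable.

Accordingly, let $\cH_{ij}$ be the space of all Hamiltonians. The values $a=\cA_H(\gamma)$ form a front in $\cH_{ij}\times\R$. By an \emph{oscillatory sheaf} we mean a sheaf on $\cH_{ij}\times\R$ whose microsupport is the Legendrian of this front, and which jumps across each sheet by one dimension, in the degree given by the Maslov index (Definition \ref{dfn:osc}). Only ordinary differential equations enter this definition.

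\begin{thm}\label{thm:main}
Let $(L_i)$ be a monotone collection of Lagrangian submanifolds with Maslov number $N\geq2$, as in Definition \ref{dfn:monotone}. If $N=2$, assume that all $L_i$ have the same number, modulo two, of Maslov index two discs through a generic point.
\begin{enumerate}
\item For $i<j$ there is an oscillatory sheaf $F_{ij}$ on $\cH_{ij}\times\R$. It is unique up to a contractible space of choices.
\item For $i_0<\dots<i_k$, the complex of multilinear morphisms
$$\Hom(F_{i_0i_1},\dots,F_{i_{k-1}i_k};F_{i_0i_k})$$
has no negative cohomology, and its $H^0$ is $\F$. The nonzero morphisms extend to a homotopy coherent associative multiplication, uniquely up to a contractible space of choices.
\item For nondegenerate $H$, the stalk of $F_{ij}$ at $(H,a)$ is the Floer complex $CF^{>a}(L_i,L_j;H)$. The multiplication in \textup{(2)} is equivalent to the filtered $A_\infty$ structure defined by holomorphic polygons.
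\end{enumerate}
If $N\geq3$, the proofs of \textup{(1)} and \textup{(2)} use no holomorphic curves.
\end{thm}

This gives a sheaf-theoretic definition of the monotone Fukaya category of any closed simply connected monotone manifold. It also gives a sheaf-theoretic definition of the small quantum cohomology ring of any closed monotone manifold (Section \ref{s:examples}).

Here is the reason why the theorem holds. As a function of $H$, the action of $\gamma$ has differential $\delta_\gamma(h)=\int h(t,\gamma(t))\,dt$. This covector determines $\gamma$, so the difference $c$ of the actions of two distinct trajectories has no critical points. This alone is not enough, since the space of Hamiltonians is not compact. We prove an inequality of \L ojasiewicz type,
$$\dist(c,\text{periods})^{1/2}\leq C(1+\|w\|)\,\|\delta_\gamma-\delta_{\gamma'}\|,$$
on arbitrarily large balls in suitable finite-dimensional spaces of perturbations $w$. The integral of $c^{-1/2}$ converges at zero, and the integral of $(1+r)^{-1}$ diverges at infinity. So a bounded perturbation moves any difference of actions through a whole period. It follows that a morphism of oscillatory sheaves is determined by its symbol modulo the Novikov variable. That variable has degree $N\geq2$, so it contributes nothing in degrees zero and one.

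\begin{remark}\label{rmk:scope}
We do not treat other coefficients, or manifolds such as Calabi--Yau hypersurfaces in which classes of positive area have Maslov index zero. We do not claim an equivalence with the particular categories of \cite{Ts1}, \cite{Ts2} or \cite{Ta2}. For $N=2$, existence in (1) is proved by Floer theory, and uniqueness by sheaf theory.
\end{remark}

\begin{remark}\label{rmk:history}
Fukaya categories were identified with categories of sheaves for cotangent bundles in \cite{NZ}, and for Weinstein manifolds in \cite{GPS2}, using \cite{NS}. Microlocal categories over the Novikov ring were constructed in \cite{Ta2}, \cite{Ts2}, \cite{IK}. The closest comparison theorem for closed manifolds is due to Kuwagaki, Petr and Shende \cite{KPS}. It applies to monotone manifolds of minimal Chern number different from one whose prequantization bundle has a suitable Weinstein filling, and it recovers the quantum cohomology of ${\mathbb{CP}}^1$ from sheaves. Theorem \ref{thm:main} needs no filling.

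Our model is Guillermou's existence and uniqueness theorem for sheaves along a compact exact Lagrangian in a cotangent bundle \cite{Gu1}, \cite{Gu2}; Section \ref{s:doubling} starts from his doubling construction. Viterbo \cite{Vi} obtained such sheaves from Floer theory. Sato's triangle is used in a similar way in \cite{Ike} and \cite{KL}. We organize Floer complexes as in \cite{AGV1}, \cite{AGV2}, and Lemma \ref{lemma:local} is a simple relative of the Mayer--Vietoris property of \cite{Va}. That solutions of zero energy can force a nontrivial quantum product was observed for pseudo-rotations in \cite{CGG}.
\end{remark}

\section{The Legendrian of action values}\label{s:geometry}

\subsection{Monotone collections}\label{ss:collections}
Let $X$ be a connected covering of a closed symplectic manifold $M$, with the lifted symplectic form and a lifted metric. Let $I\subset\Z$. For $i\in I$, let $L_i\subset X$ be a connected component of the preimage of a closed Lagrangian submanifold of $M$. Repetitions are allowed. The area $\omega$ and the Maslov index $\mu$ are defined on the relative homology $H_2(X,\coprod L_i)$ of the map $\coprod L_i\to X$.

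\begin{definition}\label{dfn:monotone}
The collection $(L_i)$ is \emph{monotone, with Maslov number $N\geq 2$}, if:
\begin{itemize}
\item[(a)] each map $\pi_1(L_i)\to\pi_1(X)$ is onto;
\item[(b)] for $i\neq j$ and $r>0$, the points within distance $r$ of both $L_i$ and $L_j$ form a bounded set;
\item[(c)] on $H_2(X,\coprod L_i)$, $\mu$ is divisible by $N$, and $\omega=\tau\mu$ for a constant $\tau>0$.
\end{itemize}
\end{definition}

In the aspherical case $\omega=\mu=0$, we may choose $\tau$ and $N$ freely, in particular $N\geq3$. Put $A=\tau N$ and $\bT=\R/A\Z$. Let $\rho(c)$ be the distance from $c$ to $A\Z$.

Join a base point to each $L_i$ by a path carrying a family of Lagrangian subspaces, as in \cite{FOOO}. By (a), every path $\gamma$ from $L_i$ to $L_j$ is homotopic to the resulting reference path. The area of a homotopy defines $\cA_0(\gamma)\in\bT$. We choose the sign so that $\cA_0$ increases along holomorphic strips. By (c), $\cA_0$ is additive under concatenation.

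\subsection{The spaces $\cH_{ij}$ and the sets $\Lambda_V$}\label{ss:H}
For $i<j$, let $\cH_{ij}$ be the space of smooth functions $H(t,x)$ on $[i,j]\times X$ that vanish for $t$ near $i$ and $j$, and do not depend on $x$ outside a compact set. A \emph{chord} of $H$ is a Hamiltonian trajectory $\gamma:[i,j]\to X$ from $L_i$ to $L_j$. Chords are the critical points of
$$\cA_H(\gamma)=\cA_0(\gamma)+\delta_\gamma(H),\qquad \delta_\gamma(h)=\int h(t,\gamma(t))\,dt.$$
By (b), chords of bounded speed stay in a compact set. Call $H$ \emph{generic} if its chords are nondegenerate and have distinct actions in $\bT$.

A nondegenerate chord and a lift $a\in\R$ of its action have a Maslov index $\deg(\gamma,a)\in\Z$. We have
\begin{equation}\label{eq:deg}
\deg(\gamma,a+A)=\deg(\gamma,a)+N,\qquad |a-\tau\deg(\gamma,a)|\leq C,
\end{equation}
where $C$ is uniform on compact families of $H$.

We will use the usual local description. Transport several of the $L_i$ by the flow to a common Darboux chart in which they are graphs of differentials $df_i$. With suitable normalizations, the chords from $L_i$ to $L_j$ are the critical points of $f_j-f_i$, and their actions are the critical values. Their degrees are the Morse indices plus $n_j-n_i$, for some integers $n_i$.

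For a finite-dimensional subspace $V\subset\cH_{ij}$, put
$$\Lambda_V=\{(H,a;\,\sigma(da-\delta_\gamma|_V))\}\subset T^*(V\times\R),$$
where $\sigma>0$, $\gamma$ is a chord of $H$, and $a\equiv\cA_H(\gamma)$ modulo $A$.

\begin{lemma}\label{lemma:finite}
Let $K\subset V$ be compact. There are arbitrarily $C^\infty$-small $H'\in\cH_{ij}$ such that every $H\in H'+K$ has finitely many chords of each given action.
\end{lemma}
\begin{proof}
Distinct trajectories have disjoint graphs, so their endpoints and actions can be perturbed independently. The space of $H\in H'+V$ together with $r$ distinct chords of equal action has expected dimension $\dim V-r+1$. By transversality it is empty over $K$ for $r=\dim V+2$ and a residual set of $H'$.
\end{proof}

\subsection{The main inequality}\label{ss:inequality}
Fix $i_0<\dots<i_k$, where $k\geq1$, and put
$$\cH=\bigoplus_{l=1}^k\cH_{i_{l-1}i_l}\subset\cH_{i_0i_k}.$$
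Write $H=\sum H_l$ for its elements. A \emph{broken chord} of $H$ is a sequence $\gamma'=(\gamma_l')$ of chords of the $H_l$, whose endpoints need not match. Its action and its covector $\delta_{\gamma'}$ are the sums of those of its pieces.

\begin{prop}\label{prop:inequality}
Let $K\subset\cH$ be a set on which the first two derivatives in $x$ are uniformly bounded. There is a constant $C$ with the following property. For every $R$ there are
\begin{itemize}
\item a finite-dimensional normed space $W=\bigoplus W_l$, with linear maps $W_l\to\cH_{i_{l-1}i_l}$, and
\item a compact set $B\subset X$,
\end{itemize}
such that the statements below hold for all $H\in K+w$ with $\|w\|\leq R$. Put $\ell=1+\|w\|$.
\begin{enumerate}
\item All chords of $H$ and of the $H_l$ lie in the interior of $B$. For two trajectories $\gamma,\gamma'$ of $H_l$ in $B$, the function $d(t)=\min(1,\dist(\gamma(t),\gamma'(t)))$ satisfies
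$$\int d(t)\,dt+\ell^{-1}\sup d(t)\leq C\|\delta_\gamma-\delta_{\gamma'}\|_{W_l^*}.$$
\item For a chord $\gamma$ and a broken chord $\gamma'$ of $H$,
\begin{equation}\label{eq:main}
\rho\big(\cA_H(\gamma)-\cA_H(\gamma')\big)^{1/2}\leq C\ell\,\|\delta_\gamma-\delta_{\gamma'}\|_{W^*}.
\end{equation}
\end{enumerate}
\end{prop}
The point is that $C$ does not depend on $R$.
\begin{proof}
All constants in this proof are independent of $R$. Choose finitely many functions on $M$, each supported in a small ball, which embed $M$ and have no common zero. Lift them to all sheets of $X$ and rescale. This gives a locally finite family $f=(f_\alpha):X\to\ell^1$ with bounded first and second derivatives, such that
$$\|f(x)-f(y)\|_1\geq\min(1,\dist(x,y)).$$

Divide $[i_0,i_k]$ into intervals $I_m$ of length $1/n$. Choose functions $0\leq\beta_m\leq2$, supported in the interior of $I_m$, with integral $1/n$. The first two $x$-derivatives of $\sum w_{m\alpha}\beta_m(t)f_\alpha(x)$ are at most $C\max|w_{m\alpha}|$, for any $n$ and any set of indices $\alpha$. So we can first choose $B$ by (b). Then let $W$ be the space of coefficients $w_{m\alpha}$ for which the support of $f_\alpha$ meets $B$, with the maximum norm.

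Put $v(t)=f(\gamma(t))-f(\gamma'(t))$. The map $df(X_H):X\to\ell^1$ is bounded by $C\ell$ and is $C\ell$-Lipschitz. Hence
$$\|\dot v\|_1\leq C\ell d\leq C\ell\|v\|_1.$$
By Gronwall's inequality, $\sup\|v\|_1\leq C\ell\int\|v\|_1$. Now take $n$ large compared with $R$. Then the relative variation of $v$ on each $I_m$ is small, so
$$\|\delta_\gamma-\delta_{\gamma'}\|_{W_l^*}=\sum_m\Big\|\int\beta_mv\,dt\Big\|_1\geq\frac12\int\|v\|_1\,dt.$$
Since $d\leq\|v\|_1$, this proves (1).

For (2), put $\nu=\|\delta_\gamma-\delta_{\gamma'}\|_{W^*}$ and $D=\sup d$. By (1), $\int d\leq C\nu$ and $D\leq C\ell\nu$. If $D$ exceeds a fixed small constant, then $\ell\nu$ is bounded below, and \eqref{eq:main} holds because $\rho\leq A$.

Otherwise join $\gamma(t)$ to $\gamma'(t)$ by the short geodesic $u(s,t)$, $0\leq s\leq1$. Then $|\partial_su|=d$. Since both ends are trajectories, the estimate for Jacobi fields gives $|\partial_tu-X_H(u)|\leq C\ell d$. At the times $i_l$, close up the strips by regions of area at most $CD^2$ whose free sides lie in $L_{i_l}$. Modulo $A$ and up to sign, the difference of actions is the sum of these areas and of $\iint\omega(\partial_su,\partial_tu-X_H)$. Therefore
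$$\rho\leq C\Big(\ell D\int d\,dt+D^2\Big)\leq C\ell^2\nu^2.\qedhere$$
\end{proof}

\subsection{The manifold $Z$}\label{ss:Z}
From now on, subspaces $V\subset\cH$ are finite-dimensional and have the form $\bigoplus V_l$. A \emph{pair} $(V,K)$ consists of such a subspace and a compact convex set $K\subset V$. Pairs form a directed set under inclusion.

Call $V$ \emph{ample at $H\in V$} if, for each $l$, the map $\gamma\mapsto\delta_\gamma|_{V_l}$ on trajectories of $H_l$ is an embedding near the set of chords of $H_l$ and pieces of chords of $H$. This condition is open in $H$ and is preserved when $V$ is enlarged. By Proposition \ref{prop:inequality}(1), it holds on any given compact set after enlarging $V$.

Define two subsets of $T^*(V\times\R^k)$. The set $\Lambda'$ is the product of the $\Lambda_{V_l}$. The set $\Lambda''$ is the pullback of $\Lambda_V$ by $(H,a_1,\dots,a_k)\mapsto(H,\sum a_l)$. Put
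$$Z=\{(H,\gamma):\ H\in\cH,\ \gamma\text{ a chord of }H,\ \gamma(i_l)\in L_{i_l}\text{ for all }l\}.$$
Let $Z_K$ be its part over $K$. Let $Z_V^\circ$ be its part over the locus where $V$ is ample.

\begin{lemma}\label{lemma:clean}
Over the ample locus, $\Lambda'$ and $\Lambda''$ are conic Lagrangian submanifolds that meet cleanly. The quotient of their intersection by $\R_{>0}\times(A\Z)^k$ is $Z^\circ_V$. The points where $H$ and all $H_l$ are generic are dense in the ample locus.
\end{lemma}
\begin{proof}
Consider the manifold $V\times X^k$ of all $H$ with a trajectory of each $H_l$. Near the trajectories in question, it embeds in $T^*V$ by ampleness.

Taking the endpoints of the pieces gives a map from this manifold to $X^{2k}$. It is a submersion. Indeed, pair by $\omega$ the variation of a final point caused by $h\in V_l$ with a solution $v(t)$ of the linearized equation. The result is $\pm\int dh(v(t))\,dt$, which is the derivative of $\delta_\gamma(h)$ along $v$. For $v\neq0$ it is nonzero for some $h$.

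Broken chords and chords are the preimages of
$$\prod_l(L_{i_{l-1}}\times L_{i_l})\quad\text{and}\quad L_{i_0}\times\Delta^{k-1}\times L_{i_k},$$
where $\Delta$ is the diagonal. These submanifolds meet cleanly. At a point of $\Lambda'\cap\Lambda''$ all the factors $\sigma$ agree, and so the chord equals the broken chord. This proves the first two statements. The last follows from Sard's theorem, since distinct chords have actions with distinct differentials.
\end{proof}

Call $(H,\gamma)\in Z$ a \emph{model point} if all sums $H_l+\dots+H_m$ are generic and, in a local description as in \ref{ss:H}, all $f_{i_l}-f_{i_{l-1}}$ have nondegenerate minima at $\gamma$. Model points exist: prescribe a trajectory and the linearized flow along it, and then perturb $H$ away from its graph. For $k=1$ we allow any chord of a generic $H$ as a model point.

Near a model point, the chord $\gamma$ and its pieces $\gamma_l$ persist. Their actions are smooth functions $S,S_l$ of the Hamiltonian, and
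\begin{equation}\label{eq:model}
S\geq\sum S_l,\qquad \deg(\gamma,S)=\sum\deg(\gamma_l,S_l),
\end{equation}
with $S=\sum S_l$ at the model point itself. Indeed, the minimum of a sum is at least the sum of the minima, and all the Morse indices vanish.

Fix a model point $z_0$. Call $(V,K)$ \emph{good} if $V$ is ample on $K$, $z_0\in Z_K$, and $Z_K$ lies in one component of $Z_V^\circ$.

\begin{lemma}\label{lemma:good}
Good pairs are cofinal.
\end{lemma}
\begin{proof}
We may assume that $V$ is ample on $K$ and that $z_0\in Z_K$. The compact set $Z_K$ meets finitely many components of $Z^\circ_V$. So it suffices to join any two points of $Z$ by a path over a finite-dimensional subspace, which we then enlarge to be ample along the path.

The paths $\gamma$ with $\gamma(i_l)\in L_{i_l}$, constant near these times, form a connected space by (a). The Hamiltonians with a given trajectory form a nonempty affine space. Hence the two points are joined by a smooth path $(H_s,\gamma_s)$ in $Z$.

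Take $W$ from Proposition \ref{prop:inequality} for the set $\{H_s\}$. For close $s,s'$, interpolate linearly between the Hamiltonians and, in charts, between the initial points of the pieces. The endpoint map is a submersion in the directions of $W\times X^k$. The implicit function theorem therefore corrects this segment, rel its ends, to a path in $Z$. Finitely many segments suffice.
\end{proof}

\section{Oscillatory sheaves}\label{s:sheaves}

\subsection{Definitions}\label{ss:definitions}
A sheaf is an object of the dg enhanced derived category of sheaves of $\F$-vector spaces. We use the microsupport estimates of \cite[\S\S5.4, 6.3, 6.4]{KS}; for unbounded complexes see \cite{RS}, \cite{JT}. A sheaf $F$ on $U\times\R$ is \emph{periodic} if it is equipped with an isomorphism $F(H,a+A)\simeq F(H,a)[-N]$.

\begin{definition}\label{dfn:osc}
Let $U$ be open in a finite-dimensional $V\subset\cH_{ij}$, and let $T$ be a finite-dimensional graded vector space. A periodic sheaf $F$ on $U\times\R$ has \emph{type $T$} if:
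\begin{enumerate}
\item $F$ is locally bounded below, and outside the zero section $\MS(F)\subset\Lambda_V$;
\item for generic $H$, a chord $\gamma$, $a\equiv\cA_H(\gamma)$ and small $\epsilon>0$, the cone of the natural map $F_{(H,a+\epsilon)}\to F_{(H,a-\epsilon)}$ is $T[-\deg(\gamma,a)]$.
\end{enumerate}
It is \emph{oscillatory} if $T=\F$. An oscillatory sheaf on $\cH_{ij}\times\R$ is a family of oscillatory sheaves on all $V\times\R$, coherently compatible with restriction.
\end{definition}

Suppose that the microsupport of a sheaf consists of covectors $\sigma(da-\xi)$ with $\sigma\geq0$ and $\xi$ locally bounded. Then the sheaf has the following \emph{continuity property}, by \cite[Prop.~5.2.3]{KS}. Its stalk at $(H,a)$ is the colimit of the stalks at $(H_n,a_n)$, whenever $a_n\downarrow a$ and $H_n\to H$ sufficiently fast.

\subsection{The sheaf $E$}\label{ss:E}
Return to the sequence $i_0<\dots<i_k$. Let $F_l$ be a sheaf of type $T_l$ for $(i_{l-1},i_l)$, and $F$ a sheaf of type $T$ for $(i_0,i_k)$. On $V\times\R^k$ put
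$$P=F_1\boxtimes\dots\boxtimes F_k,\qquad G=F(H,\textstyle\sum a_l).$$
The sheaf $\sHom(P,G)$ descends to $V\times\bT^k$, because the shifts of degree cancel. Define
\begin{align*}
\bE(V,K)&=\RG(K\times\bT^k;\sHom(P,G)),\\
\Hom(F_1,\dots,F_k;F)&=\lim_{(V,K)}\bE(V,K).
\end{align*}
All limits are derived. These multilinear morphisms compose by external product and pullback.

Introduce one more variable $c$, and put $G^c=F(H,\sum a_l+c)$. Let $E$ be the direct image of $\sHom(P,G^c)$ under the proper map $V\times\bT^k\times\R\to V\times\R$. It is periodic in $c$. Put
\begin{align*}
\bE^+(V,K)&=\RG(K\times\{0\};E),\\
\bS(V,K)&=\RG(K\times\bT^k;{\mathrm R}\dot\pi_*\muhom(P,G)),
\end{align*}
where $\dot\pi$ is the projection of the cotangent bundle minus its zero section. Thus $\bE^+$ is the complex of morphisms that strictly increase the action, and $\bS$ is the complex of symbols.

\begin{lemma}\label{lemma:E}\leavevmode
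\begin{enumerate}
\item The formation of $E$ commutes with restriction to affine subspaces of $V$. The nonzero covectors in $\MS(E)$ have the form
$$\sigma(dc-\delta_\gamma+\delta_{\gamma'}),\qquad\sigma>0,\quad c\equiv\cA_H(\gamma)-\cA_H(\gamma'),$$
where $\gamma$ is a chord and $\gamma'$ is a broken chord.
\item There is an exact triangle $\bE^+\to\bE\to\bS$ of inverse systems.
\item $\bE(V,K)[-N]\simeq\operatorname{colim}_{U\supset K}\RG(U\times[0,A);E)$, over open $U\subset V$.
\item Over the ample locus, $E$ is locally bounded below. The bound depends only on the Lagrangians and the types.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A nonzero covector of $G^c$ has nonzero $dc$-component, and no covector of $P$ does. Hence $\MS\sHom(P,G^c)\subset\MS(G^c)-\MS(P)$. The direct image keeps the covectors whose $da_l$-components vanish, and these have the stated form. Restriction in $V$ is noncharacteristic for $G^c$ and for $\sHom(P,G^c)$. So it commutes with $\sHom$, by the formula $i^!\sHom(P,G^c)=\sHom(i^{-1}P,i^!G^c)$.

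(2) Put $Y=V\times\R^k$. Sato's triangle \cite[\S\S4.3, 4.4]{KS} identifies ${\mathrm R}\dot\pi_*\muhom(P,G)$ with the cone of
$$\sHom(p_2^{-1}P,p_1^{-1}G)|_{\Delta_Y}\to\sHom(P,G).$$
Let $Y\times\R\to Y\times Y$ send $(y,c)$ to $(y+ce,y)$, where $e$ is the unit vector of $a_1$. This map is noncharacteristic for $\sHom(p_2^{-1}P,p_1^{-1}G)$. So the source is $\sHom(P,G^c)|_{c=0}$, and the arrow is restriction of morphisms to $c=0$. This arrow is compatible with restriction in $V$, and so its cones form an inverse system.

(3) Let $i$ be the inclusion of $\{c=0\}$. Then $G=i^!G^c[1]$, so $\bE(V,K)=\RG(K;i^!E[1])$. Since $\sigma\geq0$ on $\MS(E)$, the sections of $i^!E[1]$ on $U$ are the sections of $E$ on $U\times[-A,0)$. Now use periodicity.

(4) By (1), Lemma \ref{lemma:clean} and continuity, it suffices to bound the stalks over points where $H$ and all $H_l$ are generic. Each cohomology sheaf of $F|_H$ vanishes for large $a$, because $F$ is periodic and locally bounded below. By \eqref{eq:deg} and the condition on jumps, $F_{(H,a)}$ therefore lies in degrees $\geq(a-C)/\tau$.

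A constructible complex on $\R$ is the sum of its shifted cohomology sheaves. So $F_l|_{H_l}$ is freely generated, as a periodic sheaf, by its part in degrees $0,\dots,N-1$. This part is a finite extension of sheaves $\F_{\{a<b_l\}}[-e_l]$ with $|b_l|,|e_l|\leq C$. Hence $E|_H$ is a finite extension of sheaves $F(H,c+\sum b_l)[\sum e_l]$, which gives the bound.
\end{proof}

\subsection{Stationary phase}\label{ss:phase}
By Lemma \ref{lemma:E}(3), restriction to $c=0$ defines a map $\res:\bE[-N]\to\bE^+$.

\begin{prop}\label{prop:phase}
For every pair $(V,K)$ there are a larger pair $(V',K')$ and a map
$$\bE^+(V',K')\to\bE(V,K)[-N]$$
whose two compositions with $\res$ are the transition maps. The larger pair does not depend on the sheaves. In particular, $\res$ induces isomorphisms of pro-groups on cohomology.
\end{prop}
\begin{proof}
Let $K_0$ be a compact convex neighborhood of $K$ in $V$. Let $C$ be the constant of Proposition \ref{prop:inequality} for a bounded neighborhood of $K_0$. Put $\kappa=1/(4C\sqrt A)$, and choose $R$ with $\kappa\log R>4$. Let $W$ be given by that proposition for the radius $R+1$, and let $Q\subset W$ be the ball of radius $R$. Smoothing a function of $\log(1+\|w\|)$, we get a smooth $\chi:W\to[0,1]$, supported in the interior of $Q$, with
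$$\chi(0)=1,\qquad\|d\chi\|\leq\kappa/\ell,\qquad\ell=1+\|w\|.$$

Pull $E$ back to $V\times W\times\R$, and substitute $c=A\sin^2y$ with $0\leq y<\pi/2$. We have $\rho(c)^{1/2}\geq\sqrt A\sin y\cos y$. By Lemma \ref{lemma:E}(1) and \eqref{eq:main}, every nonzero covector of $E$ over $y>0$, near $K_0\times Q$, is a positive multiple of
\begin{equation}\label{eq:slope}
dy-\eta,\qquad\text{with }\|\eta|_W\|\geq2\kappa/\ell.
\end{equation}

For $0\leq y_0\leq y_1<\pi/2$, let $D(y_0,y_1)$ be the compact region
$$0\leq y\leq y_0+(y_1-y_0)\chi(w)$$
over $K_0\times Q$. We claim that, for $y_0>0$, restriction is an isomorphism
\begin{equation}\label{eq:deform}
\RG(D(y_0,y_1);E)\simeq\RG(D(y_0,y_0);E).
\end{equation}

To see this, let $\Phi(H,w,s)$ be the point $(H,w,\,y=y_0+s\chi(w))$, for $s$ near the interval $J=[0,y_1-y_0]$. The pullback of \eqref{eq:slope} has $W^*$-component $s\,d\chi-\eta|_W$. This is nonzero because $|s|<2$. Thus $\Phi$ is noncharacteristic, and every nonzero covector of $\Phi^{-1}E$ has nonzero $W^*$-component.

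Cut $\Phi^{-1}E$ off to $K_0\times Q$. The conormals of $K_0$ change neither the $W^*$-components nor the $ds$-components. Near $\partial Q$ the sheaf is independent of $s$. So the result has no nonzero multiple of $ds$ in its microsupport, and its direct image to the $s$-line is constant. This means that the sections over $K_0\times Q\times J$ restrict isomorphically to $s=0$. The fibers of $\Phi$ on this set are points or intervals, and its image is the part of $D(y_0,y_1)$ where $y\geq y_0$. Proper base change and Mayer--Vietoris give \eqref{eq:deform}.

Take the colimit as $y_0\downarrow0$, and then the limit as $y_1\uparrow\pi/2$. We obtain
$$\Gamma:=\lim_{y_1}\RG(D(0,y_1);E)\simeq\RG(K_0\times Q\times\{0\};E).$$
Put $V'=V+W$ and $K'=K_0+Q$. The regions $D(0,y_1)$ lie in $\{0\leq c<A\}$, and over $w=0$ they exhaust it. So the transition map of $\bE[-N]$ factors through $\Gamma$. The required map is the composite $\bE^+(V',K')\to\Gamma\to\bE(V,K)[-N]$.
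\end{proof}

\subsection{Symbols and leading coefficients}\label{ss:symbols}
The sheaf $\muhom(P,G)$ is supported on $\MS(P)\cap\MS(G)$. Its microsupport lies in the normal cone of these two sets \cite[Cor.~6.4.3]{KS}. For cleanly intersecting Lagrangians this cone is the conormal bundle of the intersection. By Lemma \ref{lemma:clean}, $\muhom(P,G)$ therefore defines a locally constant complex ${\mathcal M}$ on $Z^\circ_V$. If $V$ is ample on $K$, then
$$\bS(V,K)=\RG(Z_K;{\mathcal M}).$$

We compute the stalk at a model point. Near the corresponding point of $V\times\R^k$, there are natural maps
$$F_l\to T_l\otimes\F_{\{a_l<S_l\}}[-\deg\gamma_l],\qquad G\to T\otimes\F_{\{\sum a_l<S\}}[-\deg\gamma]$$
whose fibers are constant sheaves. The constant sheaves do not contribute to $\muhom$ away from the zero section.

By \eqref{eq:model}, the set $\Omega=\bigcap\{a_l<S_l\}$ lies in $\Omega'=\{\sum a_l<S\}$. The stalk of $\sHom(\F_\Omega,\F_{\Omega'})$ is therefore $\F$, generated by the inclusion. The stalk of the first term of Sato's triangle is the local cohomology of $\Omega\times\R$ relative to $\{\sum a_l+c\geq S\}$. Both sets are convex cones in the coordinates $H$, $S_l-a_l$, $c-S+\sum S_l$, so this stalk vanishes. The degrees cancel by \eqref{eq:model}. Hence
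\begin{equation}\label{eq:stalk}
{\mathcal M}_{z_0}=\Hom(T_1\otimes\dots\otimes T_k,T),
\end{equation}
compatibly with restriction to any affine subspace through the model point.

We call the image of a morphism in \eqref{eq:stalk} its \emph{leading coefficient}. It is the map induced on the jumps. In particular, it is compatible with composition.

\begin{thm}\label{thm:hom}
Suppose that $\Hom(T_1\otimes\dots\otimes T_k,T)$ vanishes in degrees $<d$ and is one-dimensional in degree $d$. Then the pro-groups $H^j\bE$ vanish for $j<d$, and the leading coefficient at any model point is an isomorphism of pro-groups $H^d\bE\simeq\F$. Over every good pair, the symbol of the nonzero class vanishes nowhere.

For a given pair and degree, these statements involve only one larger pair $(V',K')$. It depends only on the Lagrangians and the types, and the sheaves need only be defined near $K'$.
\end{thm}
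\begin{proof}
On the component of $z_0$, the complex ${\mathcal M}$ lies in degrees $\geq d$. Its $H^d$ is a local system of rank one over $\F$, hence constant. So for a good pair, $H^j\bS=0$ when $j<d$, and $H^d\bS$ consists of the locally constant functions $Z_K\to\F$.

Choose finitely many paths in $Z_V^\circ$ that join $z_0$ to connected relatively compact open sets covering $Z_K$. Let $K'$ contain the projections of these paths and sets. Then any class that comes from $(V',K')$ is constant on $Z_K$. Evaluation at $z_0$ commutes with restriction, so it identifies the pro-group $H^d\bS$ with $\F$.

Let $q$ be the composite $\bE[-N]\to\bE^+\to\bE$, and let $j<d$. By Lemma \ref{lemma:E}(2) and Proposition \ref{prop:phase}, every class in $H^j\bE$ on a large enough pair restricts to a multiple of $q$. By iteration, for any $m$ it restricts on a given good pair $(V,K)$ to an element of $q^mH^{j-mN}\bE(V,K)$, provided the first pair is large enough. By Lemma \ref{lemma:E}(3),(4), this group vanishes for some $m$ independent of the sheaves. Thus $H^j\bE$ is pro-zero.

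Finally, in the exact sequence of pro-groups
$$H^{d-N}\bE\to H^d\bE\to H^d\bS\to H^{d+1-N}\bE$$
the outer terms vanish, because $N\geq2$. Only finitely many enlargements were used, and none depended on the sheaves.
\end{proof}

\subsection{Uniqueness and multiplication}\label{ss:uniqueness}

\begin{cor}\label{cor:unique}
Let $k=1$. For every pair $(V,K)$ there is a larger pair $(V',K')$ such that any two oscillatory sheaves near $K'$ become isomorphic near $K$. If oscillatory sheaves exist near every pair, then the space of oscillatory sheaves on $\cH_{ij}\times\R$ is contractible, and in particular nonempty.
\end{cor}
\begin{proof}
We may assume that $(V,K)$ is good. Theorem \ref{thm:hom} gives a morphism near $K$ with nowhere vanishing symbol. Both sheaves are simple at $z_0$, hence along its component \cite[\S7.5]{KS}. A morphism of simple sheaves with nonzero symbol is a microlocal isomorphism \cite[Thm.~6.1.2, Prop.~6.6.1]{KS}. So the cone is constant on $U\times\R$, for a convex neighborhood $U$ of $K$. It is periodic and bounded below, hence zero.

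Let $\cO(V,K)$ be the $\infty$-groupoid of germs of oscillatory sheaves near $K$. We have shown that suitable transition maps are constant on $\pi_0$. An automorphism has leading coefficient one, and the higher homotopy groups are the negative cohomology groups of $\bE$. So, by Theorem \ref{thm:hom}, suitable transition maps kill any given $\pi_j$ at all base points.

For a good pair, $\cO(V,K)$ is $n$-truncated for some $n$, by Lemma \ref{lemma:E}(4). A composite of transition maps that kill $\pi_0,\dots,\pi_n$ in turn factors through an $n$-connected cover of the target, and so is null-homotopic. Thus the inverse system is pro-equivalent to a point. Its limit is the space in question.
\end{proof}

A \emph{multiplication} on a family $(F_{ij})$ assigns a multilinear morphism of degree zero to every increasing sequence, compatibly with composition up to coherent homotopy. In other words, it is a map of $\infty$-multicategories whose source has exactly one operation for each sequence.

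\begin{cor}\label{cor:product}
For oscillatory sheaves $F_{ij}$ on the spaces $\cH_{ij}\times\R$, statement \textup{(2)} of Theorem \ref{thm:main} holds.
\end{cor}
\begin{proof}
For good pairs the complexes $\tau_{\leq0}\bE(V,K)$ are bounded. By Theorem \ref{thm:hom}, they therefore form a system pro-isomorphic to $\F$. The limit of the complexes $\tau_{>0}\bE$ lies in positive degrees. This computes the cohomology in degrees $\leq0$.

Hence all the mapping spaces are discrete, and they form an ordinary multicategory. It remains to see that a composite of nonzero morphisms is nonzero. A model point for a sequence gives model points for its subsequences. There each factor has leading coefficient one, and so does the composite.
\end{proof}

\section{Construction without holomorphic curves}\label{s:doubling}

In this section $k=1$ and $N\geq3$. We first construct what will be the cone of $q$ on an oscillatory sheaf, and then the sheaf itself.

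\subsection{The doubled sheaf}\label{ss:doubled}
We use the following results of Guillermou (\cite{Gu1}; see also \cite[Parts 11, 12]{Gu2}). Let $\Lambda\subset\{\sigma>0\}$ be a closed conic Lagrangian submanifold whose front projection is finite. Locally on the base there are bounded simple sheaves with microsupport $\Lambda$. For such a sheaf $F$, let $\Psi^\epsilon F$ be the family of cones of $F(a+s)\to F(a)$, for $0<s<\epsilon$. On relatively compact open sets, and in the colimit as $\epsilon\to0$, the morphisms $\Psi^\epsilon F\to\Psi^\epsilon F'[j]$ are the $j$-th cohomology of $\muhom(F,F')$ away from the zero section. Consequently, finitely many local simple sheaves with compatible microlocal isomorphisms can be glued after applying $\Psi^\epsilon$.

We also use the theorem of \cite{GKS}: a homogeneous Hamiltonian isotopy acts canonically on sheaves and transports their microsupports. Since the action is canonical, an $A$-periodic isotopy acts on periodic sheaves.

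\begin{lemma}\label{lemma:double}
Near every pair $(V,K)$ there is a sheaf of type $\F\oplus\F[1-N]$.
\end{lemma}
\begin{proof}
Enlarging $V$, we may assume that it is ample on a compact convex neighborhood $K_0$ of $K$. Take $C$, $W$, $Q$ as in the proof of Proposition \ref{prop:phase}, with a radius $R$ to be fixed below. Over a neighborhood of $K_0\times Q$, the action values define an embedded $A$-periodic Legendrian $\Lambda$ in the space of one-jets, with coordinates $(H,w,a,\xi)$. Let $\Lambda_s$ be its translate by $-s$ in the variable $a$.

\emph{Step 1.} By Lemma \ref{lemma:finite}, a small periodic Legendrian isotopy makes the front projection finite. We undo this isotopy at the end of the step, using \cite{GKS}.

By the local description in \ref{ss:H}, $\deg$ is a Maslov potential on $\Lambda$. Use it to normalize the shifts of the local simple sheaves. Then $\muhom$ between any two of them is the constant sheaf $\F$, so there are unique microlocal isomorphisms, and these are compatible. Translation by $A$ changes the normalization by $[-N]$.

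Glue over a finite cover of a compact neighborhood of $K_0\times Q\times\bT$. For some small $s_0>0$, this gives a locally bounded periodic sheaf $G_{s_0}$ with microsupport $\Lambda\cup\Lambda_{s_0}$. Its jumps are $\F[-\deg]$ along $\Lambda$ and $\F[1-\deg]$ along $\Lambda_{s_0}$.

\emph{Step 2.} Let $s_0\leq s<A$. Consider points of $\Lambda$ and $\Lambda_s$ over the same $(H,w,a)$. By \eqref{eq:main}, their $W^*$-components are at distance at least $\rho(s)^{1/2}/(C\ell)$. Hence there is a smooth periodic family of functions $h_s$, equal to $0$ near $\Lambda$ and to $-1$ near $\Lambda_s$, which do not depend on the $V^*$-component of $\xi$ and satisfy
$$\|\partial h_s/\partial\xi\|_W\leq3C\ell\rho(s)^{-1/2}.$$
To construct it, smooth a function of the distance in each fiber, and patch by a partition of unity in $(s,H,w,a)$. Cut $h_s$ off outside $K_0\times Q$, and cut it off very slowly for large $\xi$.

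The contact flow of $h_s$ has base velocity $\pm\partial h_s/\partial\xi$. So it moves $H$ as little as we please. It changes $\log\ell$ by at most
$$4C\int_0^A\rho(s)^{-1/2}ds,$$
which is finite and independent of $R$. Choose $\log R$ larger than this number plus one. Then trajectories starting outside the interior of $K_0\times Q$ never reach a small neighborhood of $K\times\{0\}$. Over this neighborhood the flow fixes $\Lambda$ and carries $\Lambda_{s_0}$ to $\Lambda_s$. By \cite{GKS} we get a family $G_s$, $s<A$, with microsupport $\Lambda\cup\Lambda_s$ there, and with the same jumps.

\emph{Step 3.} Let $G$ be the nearby cycles of this family at $s=A$, restricted to $w=0$. The limit of $\Lambda\cup\Lambda_s$ is $\Lambda$. So $G$ has the required microsupport, by \cite[Thm.~6.3.1, Cor.~6.4.4]{KS}.

As in Lemma \ref{lemma:E}(4), the stalks of $G_s$ lie in degrees $\geq(a-C')/\tau$, uniformly in $s$. Hence $G$ is locally bounded below.

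Near a generic $H$, exactly two smooth sheets come together at $(\gamma,a)$. One is the sheet of $(\gamma,a)$ itself, and the other is the translate of the sheet of $(\gamma,a+A)$. Their jumps have degrees $e=\deg(\gamma,a)$ and $e+N-1$. These differ by at least two, so the extension splits.
\end{proof}

\subsection{The twisted complex}\label{ss:twisted}

\begin{prop}\label{prop:exist}
If $N\geq3$, there is an oscillatory sheaf near every pair.
\end{prop}
\begin{proof}
We may assume that the pair $(V,K)$ is good. Take $G$ from Lemma \ref{lemma:double} near a much larger pair. Theorem \ref{thm:hom} applies to its endomorphisms, with $d=1-N$. After restriction, it gives a closed endomorphism $m_1$ of degree $1-N$ with nowhere vanishing symbol.

We solve successively the equations
$$dm_r=\sum_{0<p<r}m_pm_{r-p},\qquad\deg m_r=1-rN.$$
For $r\geq2$, the obstruction is a class of degree $2-rN<1-N$. It vanishes after restriction to a suitable smaller pair. On a fixed small neighborhood of $K$, the group that contains it vanishes for all $r>r_0$, where $r_0$ does not depend on $G$ (Lemma \ref{lemma:E}). So finitely many restrictions suffice, and the initial pair can be chosen in advance.

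Let $F=\bigoplus_{n\geq0}G[-nN]$, with the differential twisted by $\sum m_r$. It is periodic and locally bounded below. Locally, its finite truncations stabilize in each degree, so it has the required microsupport.

At a generic point, and up to the shift by $\deg(\gamma,a)$, its jump has generators in degrees $nN$ and $(n+1)N-1$, for $n\geq0$. The leading coefficient of $m_1$ sends the generator of degree $(n+1)N-1$ to the generator of degree $(n+1)N$. Only the generator of degree zero survives.
\end{proof}

Together with Corollaries \ref{cor:unique} and \ref{cor:product}, this proves (1) and (2) of Theorem \ref{thm:main} for $N\geq3$.

\section{The Floer sheaf}\label{s:floer}

Now let $N\geq2$, with the assumption of Theorem \ref{thm:main} if $N=2$. We use the standard compactness, transversality and gluing theorems of monotone Floer theory \cite{Oh}, \cite{Se}, \cite{Sh}. If $X$ is not compact, we use almost complex structures that agree with a lifted one outside a compact set. Then (b) and the monotonicity lemma keep solutions of bounded energy in a compact set.

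\subsection{A strict model}\label{ss:strict}
Let $H\in\cH_{ij}$ be nondegenerate, with a regular almost complex structure that we omit from the notation. The complex $CF(H)$ has the basis $(\gamma,a)$, graded by $\deg$. It is a module over $\F[q^{\pm1}]$, where $q(\gamma,a)=(\gamma,a+A)$. The generators of action greater than $a$ span a subcomplex $CF^{>a}(H)$.

Let $H_l\in\cH_{i_{l-1}i_l}$ and $H\in\cH_{i_0i_k}$ be nondegenerate. A \emph{Floer datum} from $(H_l)$ to $H$ consists of:
\begin{itemize}
\item the strip $\R\times[i_0,i_k]$, slit along rays $(-\infty,s_l]\times\{i_l\}$ for $0<l<k$;
\item a function $H(s,t,x)$ that vanishes near the boundary and the slits, and equals $\sum H_l$ for $s\ll0$ and $H$ for $s\gg0$;
\item a domain-dependent almost complex structure with the given limits.
\end{itemize}
The boundary at height $i_l$ is mapped to $L_{i_l}$. A solution $u$ with input actions $a_l$ and output action $a$ satisfies
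\begin{equation}\label{eq:energy}
a-\sum a_l=\iint|\partial_su|^2+\iint(\partial_sH)(u).
\end{equation}

Put $e=\int\min_x(H-\sum H_l)\,dt$. For $b<e$, the data with $\iint\min_x\partial_sH>b$ form a nonempty contractible space, since the condition on $H(s,t,x)$ is convex. For $b\geq e$ there are no such data.

Let $\cP(H_1,\dots,H_k;H)$ be the complex of cubical chains of regular families of possibly broken data, filtered by $b$; compare \cite{AGV1}. A family that is regular on its boundary can be made regular by a small perturbation in the interior. So each step $b<e$ of the filtration is a resolution of $\F$. Concatenation makes $\cP$ a filtered dg multicategory. Counting rigid solutions makes the complexes $CF(H)$ a filtered algebra over it, linear over $\F[q^{\pm1}]$. Bubbling does not affect these counts, because it lowers the index by at least two.

Apply the two-sided bar construction along the augmentation $\cP\to\F$. We obtain complexes $\cC^{>a}(H)\simeq CF^{>a}(H)$ and $q$-multilinear maps
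\begin{equation}\label{eq:strict}
\cC^{>a_1}(H_1)\otimes\dots\otimes\cC^{>a_k}(H_k)\to\cC^{>a}(H),\qquad a<\sum a_l+e,
\end{equation}
which are strictly compatible with composition. A consistent choice of data over the associahedra maps the $A_\infty$ operad to $\cP$, compatibly with the augmentations. So \eqref{eq:strict} is a dg model of the directed Fukaya category, together with its action filtration and its continuation maps.

\subsection{The sheaf $\cF$}\label{ss:F}
Write $(H,a)\prec(H',a')$ if $a'<a+\int\min_x(H'-H)\,dt$. For $p=(H,a)$ with $H$ nondegenerate, put $\cC(p)=\cC^{>a}(H)$. On $V\times\R$, let $\cF$ be the sheaf associated to the presheaf
$$U\mapsto\operatorname*{colim}_{p\prec U}\cC(p).$$
Here $p$ runs over all such points of $\cH_{ij}\times\R$ that precede every point of $U$.

The stalk at $y$ is the colimit of $\cC(p)$ over $p\prec y$. This colimit is filtered, because nondegenerate Hamiltonians are dense. It can be computed along a sequence that converges to $y$ in $C^\infty$. It follows that:
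\begin{itemize}
\item the sheaves $\cF$ are periodic and compatible with restriction;
\item they are locally bounded below, by \eqref{eq:deg};
\item their stalk at a nondegenerate $H$ is $CF^{>a}(H)$;
\item the maps \eqref{eq:strict} define a strictly associative multiplication on them.
\end{itemize}

The sheaf $\cF$ is a homotopy colimit of constant complexes on the convex open sets $\{y:p\prec y\}$. Hence its nonzero covectors are positive multiples of $da-\xi$, with
\begin{equation}\label{eq:positive}
\xi(h)\geq\int\min_xh\,dt\qquad\text{for all }h\in V.
\end{equation}

Suppose that $b$ is not an action value of $H_0$. Then $\cF$ is constant near $(H_0,b)$. Indeed, the maps that change only $a$ are quasi-isomorphisms there, and the continuation maps interleave with them.

\subsection{The microsupport of $\cF$}\label{ss:SSF}
For $h\geq0$ there is a natural map $\cF(H,a)\to\cF(H+h,a)$. Fix $(H_0,a_0)$, and suppose that only finitely many chords $\gamma_1,\dots,\gamma_r$ of $H_0$ have action $a_0$. Choose disjoint compact neighborhoods $O_1,\dots,O_r$ of their graphs in $[i,j]\times X$.

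\begin{lemma}\label{lemma:local}
The following statements hold for $(H,a)$ close to $(H_0,a_0)$ and small $\epsilon,\epsilon_1,\epsilon_2\geq0$.
\begin{enumerate}
\item If $h\geq0$ vanishes on all $O_\nu$, then $\cF(H,a)\to\cF(H+\epsilon h,a)$ is a quasi-isomorphism.
\item Let $h_1,h_2\geq0$. Suppose that on each $O_\nu$ both depend only on $t$, and one of them vanishes. Then the square formed by $\cF(\,\cdot\,,a)$ at
$$H,\quad H+\epsilon_1h_1,\quad H+\epsilon_2h_2,\quad H+\epsilon_1h_1+\epsilon_2h_2$$
is homotopy cocartesian.
\end{enumerate}
\end{lemma}
\begin{proof}
Passing to filtered colimits, we may assume that the Hamiltonians involved are nondegenerate and that $a$ is not one of their action values. The action values of $H_0$ have measure zero. Choose $b>a_0$ close to $a_0$ and outside this set. Since $\cF$ is constant near $(H_0,b)$, it suffices to treat the quotients $CF^{>a}/CF^{>b}$.

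The spaces of data are contractible, so we may compute with convenient data. Use monotone homotopies in the directions $h$, $h_1$, $h_2$, and one almost complex structure independent of $s$, all close to a fixed datum for $H_0$. By \eqref{eq:energy}, the relevant solutions have arbitrarily small energy.

The graph of each such solution lies in a single $O_\nu$. Otherwise, take a sequence of counterexamples with energy tending to zero, and translate in $s$ to a point where the graph leaves the interior of $\bigcup O_\nu$. By Gromov--Floer compactness, the limit is a chord of $H_0$ of action $a_0$ other than the $\gamma_\nu$, a contradiction.

So the complexes, the maps and the homotopy split as sums over $\nu$. On $O_\nu$ the perturbations do not change the Floer equation. Therefore the continuation maps count only stationary solutions, and the homotopy is zero. A perturbation that vanishes on $O_\nu$ induces the identity on that summand. This proves (1). In (2), every summand is a square with two parallel identity arrows.
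\end{proof}

\begin{prop}\label{prop:floer}
The sheaf $\cF$ is oscillatory.
\end{prop}
\begin{proof}
Only the condition on the microsupport remains. Let $(H_0,a_0;da-\xi)$ be a covector of $\cF$ on $V\times\R$. Assume first that the set of chords of action $a_0$ is finite, as above.

Restriction to a subspace is noncharacteristic. So for each $V'\supset V$, the covector has a nonempty compact set of lifts to the microsupport on $V'\times\R$. Passing to the inverse limit, extend $\xi$ to a functional on all of $\cH_{ij}$ whose restrictions are such lifts. By \eqref{eq:positive}, $\xi$ is positive, and $\xi(\beta)=\int\beta\,dt$ for functions $\beta$ of $t$ alone.

In the situation of Lemma \ref{lemma:local}(1), the sheaf $\cF(H+\epsilon h,a)$ is independent of $\epsilon$, so $\xi(h)=0$. In the situation of (2), the sheaf $\cF(H+\epsilon_1h_1+\epsilon_2h_2,a)$ is an iterated cone of three sheaves, each independent of $\epsilon_1$ or of $\epsilon_2$. So $\xi(h_1)\xi(h_2)=0$. In both cases we use that microsupport commutes with pullback by a submersion.

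Choose cutoffs $0\leq\chi_\nu\leq1$ with disjoint supports, equal to one on $O_\nu$. For functions $\beta,\beta'\geq0$ of $t$, and $\nu\neq\nu'$, we get
$$\xi\Big(\beta\big(1-\sum\chi_\nu\big)\Big)=0,\qquad\xi(\beta\chi_\nu)\,\xi(\beta'\chi_{\nu'})=0.$$
Hence there is one $\nu$ such that $\xi(\beta(1-\chi_\nu))=0$ for all $\beta$. Some $\nu$ has this property for a sequence of cutoffs that shrink to the graphs. For any $h$, the function $h(t,x)-h(t,\gamma_\nu(t))$ is uniformly small near the graph of $\gamma_\nu$. Positivity now gives $\xi=\delta_{\gamma_\nu}$, as required.

In general, use Lemma \ref{lemma:finite} to choose $H'_n\to0$ such that the finiteness assumption holds on $H_n'+U$, for a bounded neighborhood $U$ of $H_0$ in $V$. For a suitable subsequence and suitable $\epsilon_n\downarrow0$,
$$\cF(H,a)=\operatorname*{colim}_n\cF(H+H'_n,a+\epsilon_n).$$
The microsupport of this colimit lies in the closure of the union of the microsupports of any tail. A limit of chords is a chord, and actions and covectors converge. So the limit covectors lie in $\Lambda_V$.
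\end{proof}

\subsection{The comparison}\label{ss:comparison}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:floer} and Corollaries \ref{cor:unique} and \ref{cor:product} give (1) and (2) for all $N\geq2$. They also identify $F_{ij}$ with $\cF$. By the uniqueness in (2), it remains to show that the Floer products are nonzero.

We compute the leading coefficient at a model point $(H,\gamma)$, using a datum whose Hamiltonian is independent of $s$. By \eqref{eq:energy}, the coefficient counts solutions of zero energy. The only one is $u(s,t)=\gamma(t)$. Its index is zero by \eqref{eq:model}. Its linearization is injective, by the same energy identity for the linearized equation. So the solution is regular, and it persists under small perturbations of the datum. The leading coefficient is therefore one.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{The monotone Fukaya category}\label{ss:fukaya}
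Let $X=M$ be simply connected. Consider finitely many closed connected monotone Lagrangians whose minimal Maslov numbers are divisible by $N\geq2$. Assume that their disc counts agree modulo two, which is automatic for $N\geq3$. List them periodically, with $I=\Z$. This is a monotone collection.

\begin{cor}\label{cor:fukaya}
The Fukaya $A_\infty$ category of these Lagrangians over $\F[q^{\pm1}]$ is determined, up to quasi-equivalence, by the oscillatory sheaves $F_{ij}$.
\end{cor}
\begin{proof}
Take stalks at $(0,a)$, let $a\to-\infty$, and adjoin identities. By Theorem \ref{thm:main}, this is the directed Fukaya category of the list.

If $L_i=L_j$, the unit is the only nonzero class in $H^0$ of the stalk at $(0,-\epsilon)$, for small $\epsilon>0$. To see this, compute with a small Morse function that has a single minimum. Since each Lagrangian recurs infinitely often, localizing the directed category at these classes gives the full category; see \cite[\S3.1]{GPS1}.
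\end{proof}

\subsection{Quantum cohomology}\label{ss:QH}
Let $M$ be closed and connected, with $\omega=2\tau c_1$ on $\pi_2(M)$ for some $\tau>0$. Its fundamental group is arbitrary. Let $X$ be the covering of $\overline M\times M$ that corresponds to the diagonal subgroup, and let all $L_i$ be the compact lift $\Delta$ of the diagonal. By the relative Hurewicz theorem, $H_2(X,\Delta)$ is generated by $\pi_2(M)$. So this is a monotone collection. Here $N$ is twice the minimal Chern number, and it is arbitrary if $c_1$ vanishes on $\pi_2(M)$.

The Floer theory of $\Delta$ is the Floer theory of contractible periodic orbits in $M$. Theorem \ref{thm:main} and \cite{PSS} give:

\begin{cor}\label{cor:QH}
The filtered Floer complexes of all Hamiltonians on $M$ are the stalks of the unique oscillatory sheaf of the diagonal. Its unique nonzero multiplication induces the small quantum product on $H^*(M;\F)[q^{\pm1}]$.
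\end{cor}

\subsection{The two-torus}\label{ss:torus}
Let $M=\R^2/\Z^2$ and $X=\R^2$. Let $L_0,L_1,L_2$ be lines of integer slopes $m$, $m+n$, $m+n+n'$, where $n,n'>0$. They are the graphs of $df_0,df_1,df_2$, with
$$f_1-f_0=\tfrac n2(x-x_1)^2,\qquad f_2-f_1=\tfrac{n'}2(x-x_2)^2.$$
Choose the sign of $\omega$ so that the actions are the critical values of $f_j-f_i$, as in \ref{ss:H}. The two inputs then have action zero, and the output has action
$$S=\frac{nn'}{2(n+n')}(x_1-x_2)^2.$$

Translate the lines by linear Hamiltonians, cut off far away. On this connected family each pair has one chord. So the multiplication is a constant multiple of the inclusion in \ref{ss:symbols}. The family contains a model point, where the three lines are concurrent, and so the constant is one.

Now give the product the weight $e^{-S/\hbar}$, and sum over the lifts of the second input. Writing $[x]$ for the intersection point on the torus with abscissa $x$, we get
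$$[x_1]\cdot[x_2]=\sum_{r\in\Z}\exp\Big(-\frac{nn'(x_1-x_2-r)^2}{2\hbar(n+n')}\Big)\Big[\frac{nx_1+n'(x_2+r)}{n+n'}\Big].$$
This is the addition formula for theta functions that appears in \cite{PZ} and in the comparison of \cite{Ts1}.

\end{document}
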